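\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bF}{\mathbb F}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Ht}{\widetilde H}
\newcommand{\et}{\widetilde\eta}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Character degrees of easy algebraic groups\\ over finite fields}
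\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An algebraic group is called easy if each of its geometric points lies in the neutral component of its centralizer. Boyarchenko proved that for an easy unipotent group $G$ over $\bF_q$, the character degrees of $G(\bF_q)$ are powers of $q$. We remove the assumption that $G$ is unipotent. If $G$ is any easy linear algebraic group, then every irreducible character degree of $G(\bF_q)$ is the value at $q$ of a monic divisor of the order polynomial of $G$. This property, required over all finite extensions of $\bF_q$, characterizes easy groups among connected ones. The theorem applies to unit groups of finite algebras. We deduce Onn's conjecture on the dimensions of the irreducible representations of $GL_n(\fo/\mathfrak p^r)$, in every residue characteristic.
\end{abstract}

\section{Introduction}

In 1955, J.A.~Green \cite{green} determined the irreducible characters of $GL_n(\bF_q)$. Their degrees are values at $q$ of polynomials that divide the polynomial giving the order of the group. Five years later G.~Higman \cite{higman} asked whether the character degrees of the unitriangular group are powers of $q$. I.M.~Isaacs \cite{isaacs-alg} proved this for all groups $1+J$, where $J$ is the radical of a finite dimensional $\bF_q$-algebra. Since the order of such a group is a power of $q$, his theorem is a statement of the same kind as Green's.

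\medbreak

M.~Boyarchenko \cite{bo} found a geometric condition behind Isaacs's theorem. The first main result of \cite{bo}, conjectured by V.~Drinfeld, is that the character degrees of $G(\bF_q)$ are powers of $q$ whenever $G$ is an \emph{easy} unipotent group (Definition \ref{d:easy}). This result later became part of the theory of character sheaves on unipotent groups \cite{bd,bo2}, which T.~Deshpande \cite{de2} extended to groups with solvable neutral component. Recently S.~Lipman \cite{lipman} completed the proof that a unipotent group over $\overline\bF_q$ is easy precisely when its $\mathbb L$-packets of character sheaves are singletons. These results all concern solvable groups, although many natural easy groups, such as the parabolic subgroups of $GL_n$, are neither solvable nor reductive.

\medbreak

In this paper we treat all linear algebraic groups. We show that the character degrees of an easy group are values of monic divisors of its order polynomial, and that this fails over suitable finite fields for every connected group that is not easy (Theorem \ref{t:main}). For unipotent groups the first assertion is Boyarchenko's theorem. For solvable groups, statements of this kind should also be accessible from \cite{de2}; the main new case is the nonsolvable one.

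\medbreak

Our main application concerns $GL_n(\fo/\mathfrak p^r)$, where $\fo$ is a complete discrete valuation ring with residue field $\bF_q$. U.~Onn \cite[Conjecture 1.5]{onn} conjectured that the dimensions of its primitive irreducible representations are polynomials in $\bZ[q]$ of degree at most $r\binom n2$. The dimensions are known explicitly for $n=2$ \cite{onn}, for $r=2$ \cite{singla}, and for $n=3$ under restrictions on the residue characteristic $p$ \cite{akov,ops}. The closest general result that we know is due to A.~Jackson \cite{ja1}. For every smooth affine group scheme over $\bZ$, he obtains finitely many polynomials with rational coefficients that give all the dimensions, provided that $p$ is large and fixed. We prove Onn's conjecture for all $n$, $r$ and $\fo$, with an explicit finite set of polynomials that does not depend on $\fo$ (Theorem \ref{t:onn}). The proof does not classify the representations, a problem that is regarded as intractable for $n\geq4$ (see \cite{chen2}). We say nothing about the \emph{number} of representations of a given dimension.

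\medbreak

Our strategy comes from \cite{bo}: one reduces to a Heisenberg situation by means of multiplicative local systems, and one shows that the triviality of a ``twist'' survives the reduction. We also use the results on Serre duality proved there. In place of equivariant derived categories we use Asai's twisting operator, in the form given to it for disconnected groups by Deshpande \cite{de1}. Lipman \cite[Theorem 2.2]{lipman} showed that this operator detects easy groups, and Z.~Chen \cite{chen1} studied it for groups over local rings. The main new work is the analysis of the Heisenberg situation in the presence of a reductive quotient (Section \ref{s:heis}). The form of Theorem \ref{t:structure} is reminiscent of Duflo's theory for real algebraic groups \cite{duflo}.

\section{Main definitions and results}\label{s:results}

\subsection{Conventions}

Let $q$ be a power of a prime $p$, and let $k$ be an algebraic closure of $\bF_q$. Algebraic groups are smooth and affine, and we identify them with their groups of $k$-points. In particular, centers, centralizers and kernels carry the reduced structure. If $G$ is defined over $\bF_q$, then $F$ is its Frobenius endomorphism, so that $G^{F^m}=G(\bF_{q^m})$. We write $G^\circ$ for the neutral component, $R_u(G)$ for the unipotent radical of $G^\circ$, and $[x,y]=xyx^{-1}y^{-1}$. Lang's theorem is often used without comment, for instance in the form $(G/N)^F=G^F/N^F$ for connected $N$. ``For all sufficiently divisible $m$'' means ``for all multiples $m$ of some positive integer.''

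Characters are complex. If $\eta$ is an irreducible character of a subgroup $N$ of a finite group $\Gamma$, then $\Irr(\Gamma\mid\eta)$ is the set of irreducible characters of $\Gamma$ whose restriction contains $\eta$. We use the Clifford correspondence \cite[6.11]{isaacs} and Gallagher's theorem \cite[6.17]{isaacs}. The latter says that if $N$ is normal and $\eta$ extends to a character $\et$ of $\Gamma$, then $\psi\mapsto\et\psi$ is a bijection $\Irr(\Gamma/N)\to\Irr(\Gamma\mid\eta)$.

\subsection{Easy groups and order polynomials}

\begin{defin}[\cite{bo}]\label{d:easy}
An algebraic group $G$ is \emph{easy} if $g\in Z_G(g)^\circ$ for all $g\in G(k)$.
\end{defin}

An easy group is connected, and its quotients are easy. The condition is weaker than connectedness of all centralizers, even for unipotent groups. For example, divide the $3\times3$ unitriangular group by the subgroup $\bF_p$ of its center $\bG_a$. The quotient is easy, but the centralizer of a noncentral element has $p$ components.

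Let $G$ be connected and defined over $\bF_q$. There is a unique polynomial $P_G\in\bZ[X]$, the \emph{order polynomial}, such that $|G^{F^m}|=P_G(q^m)$ for all $m$ congruent to $1$ modulo a suitable integer. It is $X^{\dim R_u(G)}$ times the usual order polynomial of the reductive quotient \cite[\S2.9]{carter}. It is monic of degree $\dim G$, and its nonzero roots are roots of unity. Hence every monic divisor $f\in\bZ[X]$ of $P_G$ satisfies
\begin{equation}\label{e:estimate}
(1-x^{-1})^{\dim G}\leq f(x)/x^{\deg f}\leq(1+x^{-1})^{\dim G}\qquad(x>1).
\end{equation}
If $G'\subset G$ is a connected subgroup defined over $\bF_q$, then $P_{G'}(x)$ divides $P_G(x)$ for infinitely many integers $x$. Therefore $P_{G'}$ divides $P_G$.

\subsection{Character degrees}

\begin{thm}[Main Theorem 1]\label{t:main}
Let $G$ be a connected linear algebraic group over $\bF_q$.
\begin{enumerate}
\item[\rm(a)] If $G$ is easy, then for every $\chi\in\Irr(G(\bF_q))$ there is a monic divisor $f\in\bZ[X]$ of $P_G$ such that $\chi(1)=f(q)$.
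\item[\rm(b)] If $G$ is not easy, then for all sufficiently divisible $m$ the conclusion of {\rm(a)} fails for the group $G\otimes\bF_{q^m}$ over $\bF_{q^m}$.
\end{enumerate}
\end{thm}

If $G$ is unipotent, then $P_G=X^{\dim G}$, and part (a) is \cite[Theorem 2.5]{bo}. In general $f$ is a power of $X$ times a product of cyclotomic polynomials, which gives the following.

\begin{cor}
If $G$ is easy, then the $p$-part of every irreducible character degree of $G(\bF_q)$ is a power of $q$.
\end{cor}

Part (a) comes from a description of the characters themselves. We say that a connected reductive group is \emph{of type $A$} if all its simple factors over $k$ are of type $A$. Tori are included.

\begin{thm}[Main Theorem 2]\label{t:structure}
Let $G$ be an easy linear algebraic group over $\bF_q$. Every irreducible character of $G^F$ has the form
\[
\Ind_{G'^F}^{G^F}(\et\,\psi),
\]
where
\begin{enumerate}
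\item[\rm(1)] $G'\subset G$ is a closed connected subgroup defined over $\bF_q$, and $L=G'/R_u(G')$ is of type $A$ with connected center;
\item[\rm(2)] $\et$ is a character of $G'^F$ whose degree is a power of $q$ and whose restriction to $R_u(G')^F$ is irreducible;
\item[\rm(3)] $\psi$ is inflated from an irreducible character of $L^F$.
\end{enumerate}
\end{thm}

\subsection{Example: unit groups of finite algebras}

Let $\fo$ be a complete discrete valuation ring with uniformizer $\varpi$ and residue field $\bF_q$, and put $\fo_r=\fo/\varpi^r\fo$. Recall that $P_{GL_n}=X^{\binom n2}\prod_{i=1}^n(X^i-1)$.

\begin{thm}\label{t:units}
Let $A$ be an $\fo$-algebra with finitely many elements. Suppose that its radical $J$ has order $q^j$ and that $A/J\cong\prod_iM_{n_i}(\bF_{q^{d_i}})$. Then every irreducible character degree of $A^\times$ is the value at $q$ of a monic divisor of $X^j\prod_iP_{GL_{n_i}}(X^{d_i})$.
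\end{thm}

Take $A=\End_\fo(M)$ for a finite $\fo$-module $M$. The polynomial then depends only on the partition giving the type of $M$. So the character degrees of $\Aut_\fo(M)$ are given by finitely many polynomials that do not depend on $\fo$. This was known in special cases, including the modules of rank two \cite{onn} and those of type $(\ell,1^n)$ \cite{ja2}. For free $\fo_r$-modules we also obtain the bound predicted by Onn.

\begin{thm}\label{t:onn}
For all $n,r\geq1$ and all $\fo$, the dimension of every irreducible representation of $GL_n(\fo_r)$ equals $f(q)$ for some monic divisor $f\in\bZ[X]$ of $X^{(r-1)n^2}P_{GL_n}$ with $\deg f\leq r\binom n2$.
\end{thm}

\section{The structure of the proofs}

\subsection{Step 1}
We work with triples $(G,H,\nu)$, where $H$ is a connected normal unipotent subgroup of $G$ and $\nu$ is a $G$-invariant central extension of $H$. In Section \ref{s:twist} we define what it means for a triple to be easy. We show that this happens exactly when the twisting operator is trivial, over every finite field, on the class functions lying over $\nu$.

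\subsection{Step 2}
In Section \ref{s:reduction} we enlarge $H$ and shrink $G$ until $R_u(G)/H$ is commutative and carries an almost nondegenerate pairing. We call the result a Heisenberg triple. Every irreducible character is induced from such a triple, and easiness is inherited at each stage. The intermediate groups need not be easy themselves, which is why the notion is defined for triples.

\subsection{Step 3}
In Section \ref{s:heis} we prove that the Heisenberg characters of the unipotent radical extend to the neutral component, for every $p$ and $q$. We then show that a Heisenberg triple is easy if and only if the group is connected, the pairing is perfect, and the reductive quotient is easy.

\subsection{Step 4}
Section \ref{s:reductive} classifies the easy reductive groups and recalls their character degrees. Section \ref{s:proofs} assembles the proofs. The facts on Serre duality that we quote from \cite{bo} are stated in Appendix A as (A1)--(A5).

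\section{The twisting operator}\label{s:twist}

\subsection{Central covers}

Let $\mu\subset\bC^\times$ be the discrete group of roots of unity of $p$-power order. For a connected algebraic group $H$, let $H^*$ be the abelian group of isomorphism classes of central extensions of $H$ by $\mu$. The neutral component of an extension $\nu\in H^*$ is a connected group $\Ht$ with an \'etale surjection $\delta:\Ht\to H$. The kernel $C$ of $\delta$ is a finite subgroup of $\mu$, and $\nu=1$ if and only if $C=1$. If $\nu$ is trivial on a connected normal subgroup $N$, then $\nu$ descends uniquely to $H/N$: one divides $\Ht$ by $\delta^{-1}(N)^\circ$.

\begin{lem}\label{l:reductive-cover}
If $N\subset H$ is connected and normal, $H/N$ is reductive, and $\nu|_N=1$, then $\nu=1$.
\end{lem}

\begin{proof}
We may assume that $N=1$. Then $\Ht$ is connected and reductive, so its center has no element of order $p$.
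\end{proof}

A Frobenius endomorphism $\sigma$ of $H$ that fixes $\nu$ lifts uniquely to a Frobenius endomorphism of $\Ht$ that is trivial on $C$. The \emph{trace function} of $\nu$ is the homomorphism
\[
\nu_\sigma:H^\sigma\to\mu,\qquad \nu_\sigma(\delta(a))=a\,\sigma(a)^{-1}.
\]
It depends multiplicatively on $\nu$, and its image is $C$ by Lang's theorem for $\Ht$. Consequently,
\begin{equation}\label{e:inj}
\nu\mapsto\nu_\sigma\ \text{ is injective on the $\sigma$-fixed elements of }H^*.
\end{equation}

\subsection{Class functions}

Let $G$ be a possibly disconnected algebraic group over $\bF_q$. Consider the coset $GF$ in the abstract group $G\rtimes\langle F\rangle$. Every $\sigma\in GF$ acts on $G$ as a Frobenius endomorphism. Put
\[
X(G)=\{(g,\sigma)\mid\sigma\in GF,\ g\in G^\sigma\},
\]
and let $\cC(G)$ be the algebra of functions $X(G)\to\bC$ that are invariant under conjugation by $G$. The \emph{twisting operator} on $\cC(G)$ is
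\[
(\Theta f)(g,\sigma)=f(g,g\sigma).
\]
We write $\cC_m(G)$ when $F$ is replaced with $F^m$.

A class function $f$ on $G^F$ defines an element of $\cC(G)$ that equals $f(g)$ at $(g,F)$ and vanishes when $\sigma$ is not conjugate to $F$. If $G$ is connected, all elements of $\cC(G)$ arise in this way.

For a closed $F$-stable subgroup $G_1\subset G$, define $\Ind:\cC(G_1)\to\cC(G)$ by
\[
(\Ind f)(g,\sigma)=\sum f(x^{-1}gx,x^{-1}\sigma x).
\]
The sum is over the cosets $xG_1$ with $(x^{-1}gx,x^{-1}\sigma x)\in X(G_1)$. These are $\sigma$-fixed points of $G/G_1$, so there are finitely many. On class functions of $G_1^F$ this is ordinary induction to $G^F$, because $x^{-1}Fx$ is $G_1$-conjugate to $F$ exactly when $x\in G^FG_1$.

\begin{lem}\label{l:formal}
\begin{enumerate}
\item[\rm(a)] The operator $\Theta$ is an algebra automorphism. It commutes with $\Ind$ and with pullback along homomorphisms defined over $\bF_q$.
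\item[\rm(b)] Let $\delta:\widetilde S\to S$ be a surjective homomorphism of connected groups over $\bF_q$ whose kernel is a finite central $F$-fixed group, embedded in $\bC^\times$. Then the character $\delta(a)\mapsto aF(a)^{-1}$ of $S^F$ is fixed by $\Theta$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), note that $(g,\sigma)$ lies in $X(G_1)$ if and only if $(g,g\sigma)$ does; the rest is clear. In (b), the corresponding element of $\cC(S)$ is $(g,\sigma)\mapsto a\sigma(a)^{-1}$, where $\delta(a)=g$. Its value at $(g,g\sigma)$ is $a\cdot a\sigma(a)^{-1}a^{-1}$. This equals $a\sigma(a)^{-1}$, since the latter is central.
\end{proof}

\subsection{Triples}\label{ss:triples}

A \emph{triple} $(G,H,\nu)$ over $\bF_q$ consists of a possibly disconnected algebraic group $G$ over $\bF_q$, a closed connected normal unipotent $F$-stable subgroup $H$, and an element $\nu\in H^*$ fixed by $G$ and by $F$. Put
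\[
\cC(G,\nu)=\{f\in\cC(G)\mid f(hg,\sigma)=\nu_\sigma(h)f(g,\sigma)\text{ for }h\in H^\sigma\}.
\]
This space contains $\Irr(G^F\mid\nu_F)$, and is spanned by it if $G$ is connected.

By (A1), $G$ acts algebraically on $\Ht$, trivially on $C$. By uniqueness of lifts, $\delta(a)\in H$ acts as conjugation by $a$. Form the algebraic group $E=\Ht\rtimes G$, in which $C$ is central. The group $E\rtimes\langle F\rangle$ acts on the set $G$ by
\[
(a,x)*g=\delta(a)\,xgx^{-1}\qquad(a\in\Ht,\ x\in G\rtimes\langle F\rangle).
\]
The stabilizer of $g$ in $E$ is
\[
Z_g=\{(a,x)\in E\mid\delta(a)=[g,x]\}.
\]
It contains the element $\tau_g=(1,g)$. It is a central extension by $C$ of the group $N_g=\{x\in G\mid[g,x]\in H\}$, so it defines a class $\kappa_g\in(N_g^\circ)^*$. If $F(g)=g$, the trace function of this class is
\begin{equation}\label{e:kappa}
(\kappa_g)_F(x)=\nu_F([g,x]).
\end{equation}
In particular $\kappa_g|_H=1$, by \eqref{e:inj} applied to a power of $F$ that fixes $g$.

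\begin{defin}
An element $g\in G$ is \emph{$\nu$-regular} if $\kappa_g=1$, that is, if $C\cap Z_g^\circ=1$. The triple is \emph{easy} if $\tau_g\in Z_g^\circ$ for every $\nu$-regular $g$.
\end{defin}

Thus $(G,1,1)$ is easy if and only if $G$ is easy.

\subsection{A criterion for easiness}

For $H=1$ and connected $G$, the next result is \cite[Theorem 2.2]{lipman}.

\begin{prop}\label{p:criterion}
Let $(G,H,\nu)$ be a triple.
\begin{enumerate}
\item[\rm(a)] The space $\cC(G,\nu)$ is stable under $\Theta$.
\item[\rm(b)] If the triple is easy, then $\Theta$ is the identity on $\cC_m(G,\nu)$ for all $m$.
\item[\rm(c)] If $g$ is $\nu$-regular and $\tau_g\notin Z_g^\circ$, then for all sufficiently divisible $m$ there is $f\in\cC_m(G,\nu)$ with $f(g,gF^m)\neq f(g,F^m)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Y=\{(g,s)\in G\times EF\mid s*g=g\}$, on which $z\in E$ acts by $(g,s)\mapsto(z*g,zsz^{-1})$. Let $\cD$ be the space of $E$-invariant functions on $Y$ such that $f(g,\zeta s)=\zeta^{-1}f(g,s)$ for $\zeta\in C$. We regard $X(G)$ as the subset of $Y$ where $s=(1,\sigma)$.

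We claim that restriction is a bijection $\cD\to\cC(G,\nu)$. An element $(b,x)\in E$ carries $(g,\sigma)\in X(G)$ to
\[
\bigl(\delta(b)g',\,(b\,\sigma'(b)^{-1},\sigma')\bigr),\qquad\text{where }g'=xgx^{-1},\ \sigma'=x\sigma x^{-1}.
\]
By Lang's theorem for $\Ht$, every orbit in $Y$ therefore meets $X(G)$. The displayed point lies in a $C$-translate of $X(G)$ exactly when $h=\delta(b)$ belongs to $H^{\sigma'}$, and it then equals $(hg',\nu_{\sigma'}(h)\sigma')$. So a function on $X(G)$ extends to an element of $\cD$ exactly when it lies in $\cC(G,\nu)$. This proves the claim.

If $(g,s)\in Y$ and $z\in Z_g^\circ$, then Lang's theorem gives $y\in Z_g^\circ$ with $zs=ysy^{-1}$. Hence
\begin{equation}\label{e:lang}
f(g,zs)=f(g,s)\qquad(f\in\cD,\ z\in Z_g^\circ).
\end{equation}

(a) It suffices to show that for $f\in\cD$ the function $(g,s)\mapsto f(g,\tau_gs)$ lies in $\cD$. Equivariance under $C$ and invariance under $G$ are clear. Let $z=(b,1)$ and $g'=z*g=\delta(b)g$. The morphism
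\[
\iota:\Ht\to Z_{g'},\qquad\iota(c)=\bigl(g'(c)\,c^{-1},\delta(c)\bigr),
\]
takes $1$ to $1$, so its image lies in $Z_{g'}^\circ$. We have
\[
z\tau_gz^{-1}=\bigl(b\,g(b^{-1}),g\bigr)=\iota(b^{-1})\tau_{g'}.
\]
Invariance under $z$ now follows from \eqref{e:lang}.

(b) If $g$ is not $\nu$-regular, then \eqref{e:lang}, applied to a nontrivial element of $C\cap Z_g^\circ$, shows that every $f\in\cD$ vanishes over $g$. If $g$ is $\nu$-regular, apply \eqref{e:lang} to $z=\tau_g$. The same argument works for $F^m$.

(c) Take $m$ such that $F^m$ fixes $g$ and acts trivially on $Z_g/Z_g^\circ$. The group $C$ embeds in the center of this quotient. For $z\in Z_g$, put $f(g,zF^m)=\zeta^{-1}$ if $z\in\zeta Z_g^\circ$ with $\zeta\in C$, and $f(g,zF^m)=0$ if $z\notin CZ_g^\circ$. This function is $Z_g$-invariant. Extend it by $E$-invariance over the orbit of $g$, and by zero elsewhere. Then $f(g,F^m)=1$, while $f(g,\tau_gF^m)\neq1$.
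\end{proof}

\section{The reduction process}\label{s:reduction}

This section adapts \cite[\S7]{bo} to groups that are not unipotent.

\subsection{Refinements}

Let $(G,H,\nu)$ be a triple. Let $H_1\supset H$ be a closed connected normal unipotent $F$-stable subgroup of $G$, and let $\nu_1\in H_1^*$ be an $F$-fixed extension of $\nu$. The stabilizer $G_1$ of $\nu_1$ in $G$ is closed by (A1), and it contains $H_1$. We call the triple $(G_1,H_1,\nu_1)$ a \emph{refinement} of $(G,H,\nu)$. A triple obtained by finitely many refinements is said to be \emph{derived} from $(G,H,\nu)$. These relations persist when $F$ is replaced with a power.

\begin{lem}\label{l:refine}
In this situation:
\begin{enumerate}
\item[\rm(a)] induction is a bijection $\Irr(G_1^F\mid(\nu_1)_F)\to\Irr(G^F\mid(\nu_1)_F)$;
\item[\rm(b)] if $(G,H,\nu)$ is easy, so is $(G_1,H_1,\nu_1)$.
\end{enumerate}
\end{lem}

\begin{proof}
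By \eqref{e:inj}, the stabilizer of $(\nu_1)_F$ in $G^F$ is $G_1^F$. So (a) is the Clifford correspondence.

For (b), note that $\Ind$ maps $\cC(G_1,\nu_1)$ into $\cC(G,\nu)$. We claim that this map is injective. If $(g,\sigma)\in X(G_1)$ and $h\in H_1^\sigma$, then
\[
(\Ind f)(hg,\sigma)=\sum(x\cdot\nu_1)_\sigma(h)\,f(x^{-1}gx,x^{-1}\sigma x),
\]
where the set of cosets $xG_1$ in the sum does not depend on $h$. By \eqref{e:inj}, different cosets give different characters $(x\cdot\nu_1)_\sigma$ of $H_1^\sigma$. If $\Ind f=0$, linear independence of characters shows that the term $f(g,\sigma)$ vanishes. This proves the claim.

Now let $f\in\cC(G_1,\nu_1)$. By Proposition \ref{p:criterion}(a), $\Theta f-f$ lies in the same space. By Lemma \ref{l:formal}(a) and Proposition \ref{p:criterion}(b), it is killed by $\Ind$. Thus $\Theta f=f$. The same holds for all powers of $F$, so the refinement is easy by Proposition \ref{p:criterion}(c).
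\end{proof}

\subsection{Heisenberg triples}

Given a triple, put $U=R_u(G)$ and $V=U/H$. If $V$ is commutative, then (A3) provides a homomorphism $\vp:V\to V^*$. The pullback of $\vp(uH)$ to $U$ is $\kappa_u|_U$.

\begin{defin}
The triple is a \emph{Heisenberg triple} if $V$ is commutative and $K=\Ker\vp$ is finite.
\end{defin}

\begin{prop}\label{p:reduction}
Let $(G,H,\nu)$ be a triple and let $\chi\in\Irr(G^F\mid\nu_F)$. There is a Heisenberg triple $(G',H',\nu')$ derived from $(G,H,\nu)$ such that $\chi$ is induced from an element of $\Irr(G'^F\mid\nu'_F)$.
\end{prop}

\begin{proof}
We use induction on $\dim G-\dim H$. Suppose the triple is not a Heisenberg triple, and define $H_1\supsetneq H$ as follows. If $V$ is not commutative, let $H_1/H$ be the last nontrivial term of its lower central series. If $V$ is commutative, let $H_1/H=(\Ker\vp)^\circ$.

In both cases $H_1$ is connected, $F$-stable and normal in $G$, and $[U,H_1]\subset H$. Moreover, the homomorphism $V\to(H_1/H)^*$ of (A3) vanishes on $H_1/H$. In the first case this is because its target is commutative and $H_1/H\subset[V,V]$. In the second case it holds by construction.

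By (A4), $\nu$ has an $F$-fixed extension $\nu_1\in H_1^*$. By Gallagher's theorem, the elements of $\Irr(H_1^F\mid\nu_F)$ are the products of $(\nu_1)_F$ with the characters of $(H_1/H)^F$. By (A2), each of these products is the trace function of an $F$-fixed extension of $\nu$. We may therefore choose $\nu_1$ so that $\chi$ lies over $(\nu_1)_F$. Now apply Lemma \ref{l:refine}(a) and the induction hypothesis.
\end{proof}

\section{Analysis of Heisenberg triples}\label{s:heis}

\subsection{Setup}\label{ss:setup}

Throughout this section $(G,H,\nu)$ is a Heisenberg triple, with $U$, $V$, $\vp$ and $K$ as above. Put $L=G^\circ/U$, and let $\widehat K$ be the preimage of $K$ in $U$. By (A2), $\vp$ is surjective.

The formula $\langle uH,vH\rangle=\nu_F([u,v])$ defines an alternating bicharacter on $V^F=U^F/H^F$. Its radical is $K^F$, by \eqref{e:kappa} and \eqref{e:inj}. The standard theory of finite Heisenberg groups shows that every $\eta\in\Irr(U^F\mid\nu_F)$ vanishes outside $\widehat K^F$ and has degree
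\begin{equation}\label{e:heis-degree}
\eta(1)=q^{(\dim V)/2}\,|K^F|^{-1/2}.
\end{equation}
If $K=1$, there is exactly one such $\eta$.

\subsection{Regular elements}

\begin{lem}\label{l:regular}
\begin{enumerate}
\item[\rm(a)] Every $g\in\widehat K$ is $\nu$-regular, and $N_g^\circ=G^\circ$.
\item[\rm(b)] Every connected component of $G$ contains a $\nu$-regular element.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The connected group $G^\circ$ centralizes the finite normal subgroup $K$ of $G/H$, so $N_g^\circ=G^\circ$. Since $\kappa_g|_U=1$, Lemma \ref{l:reductive-cover} applies.

(b) In the given component, choose $g_0$ whose image in $G/U$ normalizes a Borel subgroup of $L$ and a maximal torus in it. The connected centralizer $\overline M$ of this image in $L$ is reductive \cite[Th\'eor\`eme 1.8]{dm2}. Let $M$ be the preimage of $\overline M$ in $G$. It is connected.

All elements of $Ug_0$ induce the same automorphism $\gamma$ of $V$. Put $W=(V^\gamma)^\circ$, and let $\widehat W$ be its preimage in $U$. For $g\in Ug_0$ we have $\widehat W=(N_g\cap U)^\circ$, and $\kappa_g|_{\widehat W}$ descends to an element $\kappa'_g\in W^*$. For $u\in U$ and $w\in\widehat W$ we have $[ug,w]=u[g,w]u^{-1}\cdot[u,w]$. Comparing trace functions for a suitable power of $F$ gives
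\[
\kappa'_{ug}=\kappa'_g\cdot\vp(uH)|_W.
\]
The composition $V\to V^*\to W^*$ is surjective by (A2). Hence the set
\[
R=\{g\in Ug_0\mid\kappa'_g=1\}
\]
is a coset of a closed subgroup of $U$ that contains $H$ and has dimension $\dim U-\dim W$. This set is stable under conjugation by $M$.

Fix $g\in R$. The subset $\{hugu^{-1}\mid h\in H,\ u\in U\}$ of $R$ is a coset of the preimage of $(1-\gamma)V$ in $U$. This preimage is closed and connected, and its dimension is also $\dim U-\dim W$. So the subset is a connected component of $R$, and is therefore stable under $M$. It follows that $M\subset U\cdot N_g$.

Thus $N_g^\circ$ maps onto $\overline M$, and the neutral component of the kernel is $\widehat W$. Hence $N_g^\circ/\widehat W$ is reductive. Since $\kappa_g$ is trivial on $\widehat W$, Lemma \ref{l:reductive-cover} gives $\kappa_g=1$.
\end{proof}

\subsection{Extension of Heisenberg characters}\label{ss:extension}

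The next result replaces the existence of the Weil representation. As in G\'erardin's treatment of the classical case \cite{gerardin}, we normalize intertwining operators on the vectors fixed by an isotropic subgroup.

\begin{prop}\label{p:extension}
Every $\eta\in\Irr(U^F\mid\nu_F)$ extends to a character of $(G^\circ)^F$.
\end{prop}

\begin{proof}
We may assume that $G$ is connected. By Lemma \ref{l:regular}(a) and \eqref{e:kappa}, $\nu_F([g,x])=1$ for $g\in\widehat K^F$ and $x\in G^F$. As $\eta$ is supported on $\widehat K^F$, it is $G^F$-invariant. By \cite[11.31]{isaacs}, it is enough to extend $\eta$ to the preimage of a Sylow $\ell$-subgroup of $L^F$ for each prime $\ell$. For $\ell\neq p$ this is possible by \cite[8.16]{isaacs}, since $U^F$ is a $p$-group. It remains to treat $\ell=p$.

Choose an $F$-stable Borel subgroup $B\subset G$ and an $F$-stable maximal torus $T\subset B$. Let $\lambda:\bG_m\to T$ be a cocharacter over $\bF_q$ that pairs positively with all roots of $B/U$; the sum of the positive coroots is one such. For a connected group $M$ on which $\bG_m$ acts through $\lambda$, let $M_0$ be the group of fixed points. Let $M_\pm$ be the group of elements $x$ such that $\lambda(t)^{\pm1}\cdot x\to1$ as $t\to0$. We use the following facts from \cite[\S2.1]{cgp}. These three groups are connected, and $M_0$ normalizes $M_\pm$. Their formation preserves equivariant surjections. If $M$ is unipotent, multiplication $M_-\times M_0\times M_+\to M$ is bijective.

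In particular, $G_+$ maps onto the unipotent radical of $B/U$, with kernel $U_+$. So $U^FG_+^F$ is the preimage of a Sylow $p$-subgroup of $L^F$.

We first show that
\begin{equation}\label{e:contract}
\nu|_{H_+}=1\qquad\text{and}\qquad\nu|_{H_-}=1.
\end{equation}
Let $M=\delta^{-1}(H_\pm)^\circ$. The connected group $M_0$ maps into $(H_\pm)_0=1$, so it is finite, and hence trivial. It contains $C\cap M$, which proves \eqref{e:contract}.

We have $V^F=V_-^F\times V_0^F\times V_+^F$ and $K\subset V_0$. Since $[U_\pm,U_0U_\pm]\subset H\cap U_\pm=H_\pm$, it follows from \eqref{e:contract} that $V_\pm^F$ is orthogonal to $V_0^FV_\pm^F$. The radical of $\langle\ ,\ \rangle$ lies in $V_0^F$, so the pairing between $V_+^F$ and $V_-^F$ is perfect.

Let $D=H^FU_+^F$, a normal subgroup of $U^F$. By \eqref{e:contract}, $\nu_F$ extends to a linear character $\nu_+$ of $D$ that is trivial on $U_+^F$. By the previous paragraph, $U^F$ permutes the extensions of $\nu_F$ to $D$ transitively, and the stabilizer of $\nu_+$ is $DU_0^F$. Let $(\rho,\Omega)$ be a representation with character $\eta$. Let $\Omega_0\subset\Omega$ be the subspace of $U_+^F$-invariants, which is the $\nu_+$-isotypic subspace. By Clifford's theorem, $\Omega_0$ is nonzero and irreducible under $DU_0^F$. As $D$ acts by scalars, it is irreducible under $U_0^F$.

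For $y\in G_+^F$ there is an invertible operator $\rho'(y)$ on $\Omega$, unique up to a scalar, such that
\[
\rho'(y)\rho(u)\rho'(y)^{-1}=\rho(yuy^{-1})\qquad(u\in U^F).
\]
It preserves $\Omega_0$, because $y$ normalizes $U_+^F$. On $\Omega_0$ it commutes with $U_0^F$, because $[y,U_0^F]\subset U_+^F$. By Schur's lemma we can normalize $\rho'(y)$ to be the identity on $\Omega_0$. Then $\rho'$ is a homomorphism, and it agrees with $\rho$ on $U^F\cap G_+^F=U_+^F$. Hence $uy\mapsto\rho(u)\rho'(y)$ extends $\rho$ to $U^FG_+^F$.
\end{proof}

\subsection{Easy Heisenberg triples}

We will use the following standard fact. Suppose that $q>3$, and that $\overline B$ is a Borel subgroup of a split connected reductive group over $\bF_q$. Then every root is nontrivial on the rational points of a split maximal torus of $\overline B$, and therefore
\begin{equation}\label{e:commutator}
[\overline B^F,\overline B^F]=R_u(\overline B)^F.
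\end{equation}

\begin{thm}\label{t:heis}
A Heisenberg triple $(G,H,\nu)$ is easy if and only if $G$ is connected, $K=1$, and $L$ is easy.
\end{thm}

\begin{proof}[Proof of necessity]
Assume that the triple is easy. If $g$ is $\nu$-regular, then $\tau_g\in Z_g^\circ$, and projection to $G$ gives $g\in G^\circ$. So $G$ is connected by Lemma \ref{l:regular}(b).

Let $g\in\widehat K$, and let $c_g:U\to\Ht$ be as in (A5). The elements $(c_g(u),u)$ form a connected subset of $Z_g$ containing $1$, so $(c_g(g),g)\in Z_g^\circ$. By Lemma \ref{l:regular}(a), $g$ is $\nu$-regular, so $(1,g)\in Z_g^\circ$ as well. Therefore $c_g(g)\in C\cap Z_g^\circ=1$. By (A5), $K=1$.

Fix $m$, and let $\et$ be an extension to $G^{F^m}$ of the unique element of $\Irr(U^{F^m}\mid\nu_{F^m})$. For $\psi\in\cC_m(L)$, both $\et$ and $\et\psi$ lie in $\cC_m(G,\nu)$. Hence
\[
\et\psi=\Theta(\et\psi)=\Theta(\et)\,\Theta(\psi)=\et\,\Theta(\psi).
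\]
Multiplication by $\et$ is injective on $\cC_m(L)$ by Gallagher's theorem, so $\Theta\psi=\psi$. By Proposition \ref{p:criterion}(c), $L$ is easy.
\end{proof}

\begin{proof}[Proof of sufficiency]
Assume the three conditions, and suppose that $g$ is $\nu$-regular with $\tau_g\notin Z_g^\circ$. Choose a Borel subgroup $B\ni g$ and a maximal torus $T\subset B$. Choose a cocharacter $\lambda$ of $T$ that pairs positively with the roots of $B/U$ and nontrivially with every nonzero weight of $T$ on the Lie algebra of $G$. Then $G_0=Z_G(T)$.

Replacing $F$ with a power, we may assume that all these data are defined over $\bF_q$, that $T$ is split, and that $q>3$. By Proposition \ref{p:criterion}(c), we may also assume that $(\Theta f)(g,F)\neq f(g,F)$ for some $f\in\cC(G,\nu)$. By Proposition \ref{p:extension} and Gallagher's theorem, $f=\et\psi$, where $\et$ extends the unique character $\eta$ and $\psi\in\cC(L)$. Since $L$ is easy, $\Theta\psi=\psi$. We will reach a contradiction by showing that $\et|_{B^F}$ is fixed by $\Theta$.

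Keep the notation of \S\ref{ss:extension}, and let $G^F$ act on $\Omega$ with character $\et$. Put $Q=TG_+$ and $S=HQ$. We have $B=UQ$, $U\cap Q=U_+$ and $H\cap Q=H_+$. These intersections are connected, so $B^F=U^FQ^F$ and $S^F=H^FQ^F$.

Since $Q$ normalizes $U_+$ and $[Q,U_0]\subset U_+$, the group $Q^F$ acts on $\Omega_0$ by scalars. The resulting character is trivial on $U_+^F$, and hence on $G_+^F$ by \eqref{e:commutator}. So $S^F$ acts on $\Omega_0$ through a linear character $\omega$. It has the form $\omega=\omega_1\omega_2$, where $\omega_1$ extends $\nu_F$ and is trivial on $Q^F$, and $\omega_2$ is pulled back along $S\to S/HG_+\cong T$.

We claim that $\Theta\omega=\omega$. The character $\omega_2$ is fixed because $T$ is easy. For $\omega_1$, consider the surjection
\[
\Ht\rtimes Q\to S,\qquad(a,y)\mapsto\delta(a)y.
\]
The first projection identifies its kernel, as a variety, with $\delta^{-1}(H_+)$. By \eqref{e:contract}, the kernel is therefore the direct product of $C$ and its own neutral component. Dividing $\Ht\rtimes Q$ by this neutral component gives a connected group $\widetilde S\to S$ with kernel $C$. The associated character of $S^F$ is $\omega_1$. So the claim follows from Lemma \ref{l:formal}(b).

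The stabilizer of $\nu_+$ in $B^F$ is $I=S^FU_0^F$, and $\et|_{B^F}$ is induced from the representation $\Omega_0$ of $I$. As $K=1$, the pairing on $V_0^F$ is nondegenerate. So the character of $U_0^F$ on $\Omega_0$ vanishes outside $H_0^F$. It follows that the character of $I$ on $\Omega_0$ vanishes outside the normal subgroup $S^F$, on which it is proportional to $\omega$. It is thus a scalar multiple of $\Ind_{S^F}^I\omega$. Consequently $\et|_{B^F}$ is a scalar multiple of $\Ind_{S^F}^{B^F}\omega$, which is fixed by $\Theta$ by Lemma \ref{l:formal}(a).
\end{proof}

\section{Easy reductive groups}\label{s:reductive}

In this section $L$ is a connected reductive group over $\bF_q$, and $N(L)$ is its number of positive roots. The arguments are standard consequences of the theory of these groups.

\subsection{Classification}

\begin{prop}\label{p:classification}
The group $L$ is easy if and only if it is of type $A$ and its center $Z$ is connected.
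\end{prop}

\begin{proof}
The centralizer of a regular unipotent element $u$ is the product of $Z$ and a unipotent group. If $p$ is a bad prime for $L$, then $u\notin Z_L(u)^\circ$. For these two facts see \cite[\S4]{springer}.

Suppose $L$ is easy. For $z\in Z$ we have $zu\in Z_L(zu)^\circ=Z_L(u)^\circ$, which forces $z\in Z^\circ$. So $Z$ is connected. Suppose $L$ has an adjoint simple quotient $L_1$ that is not of type $A$. Since $L_1$ is easy, $p$ is good for it. Some simple root $\alpha$ has coefficient $c>1$ in the highest root, and $c$ is prime to $p$. Choose $s$ in a maximal torus of $L_1$ such that $\alpha(s)$ has order $c$ and the other simple roots are trivial on $s$. The highest root is also trivial on $s$, so $M=Z_{L_1}(s)^\circ$ is semisimple. If $v\in M$ is regular unipotent, then $Z_{L_1}(sv)^\circ=Z_M(v)^\circ$ is unipotent. It does not contain $sv$, a contradiction.

Conversely, suppose $L$ is of type $A$ and $Z$ is connected. Up to a bijective homomorphism, $L/Z$ is a product of groups $PGL_n$. It is easy, because centralizers in $GL_n$ are connected. Given $g\in L$, the preimage $M$ of $Z_{L/Z}(gZ)^\circ$ is connected and contains $g$. The morphism $x\mapsto[g,x]$ maps $M$ to the finite group $Z\cap[L,L]$, so it is constant. Hence $g\in M\subset Z_L(g)^\circ$.
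\end{proof}

\begin{rem}
This differs from the criterion mentioned in passing, for characteristic zero, in \cite[\S2.2]{bo}. For example, $PGL_2$ is easy and $GSp_4$ is not. Nothing in \cite{bo} depends on that criterion.
\end{rem}

\subsection{Degrees}

\begin{lem}\label{l:typeA}
If $L$ is easy and $\psi\in\Irr(L^F)$, then $\psi(1)=f(q)$ for a monic divisor $f$ of $P_L$ with $\deg f\leq N(L)$.
\end{lem}

\begin{proof}
The center of $L$ is connected. So Lusztig's Jordan decomposition \cite[Theorem 4.23]{lusztig} gives
\[
\psi(1)=\frac{|L^F|_{p'}}{|M^F|_{p'}}\,\psi_u(1).
\]
Here $M$ is the centralizer of a rational semisimple element of the dual group, and $\psi_u$ is a unipotent character of $M^F$. The group $M$ is connected, of type $A$, and of the same rank as $L$. Since $L$ and its dual have the same order polynomial, $P_M$ divides $P_L$.

By \cite[\S13.8]{carter}, $\psi_u(1)$ is the value at $q$ of a product of polynomials, one for each $F$-orbit of simple factors of $M$. For an orbit of $d$ factors of type $A_{n-1}$, the polynomial is
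\[
Y^{\sum(i-1)\pi_i}\,\frac{\prod_{i=1}^n(Y^i-\epsilon^i)}{\prod_h(Y^h-\epsilon^h)},\qquad Y=X^d.
\]
Here $\epsilon=\pm1$, $\pi$ is a partition of $n$, and $h$ runs over the hook lengths of $\pi$. This is a monic polynomial of degree at most $\binom n2$ in $Y$. It divides the order polynomial $Y^{\binom n2}\prod_{i=2}^n(Y^i-\epsilon^i)$ of the corresponding factor. So $\psi_u(1)=f_u(q)$, where $f_u$ is monic, divides $P_M$, and has degree at most $N(M)$. The polynomial $f=X^{N(M)-N(L)}f_u\,P_L/P_M$ has the required properties.
\end{proof}

\begin{lem}\label{l:noneasy}
If $L$ is not easy, there is $\varepsilon>0$ with the following property. For all sufficiently divisible $m$, the group $L^{F^m}$ has an irreducible character of degree $tq^{mb}$, with $b\in\bZ$ and $\varepsilon\leq t\leq2/3$.
\end{lem}

\begin{proof}
We may assume that $L$ is split. If $L$ is not of type $A$, the tables in \cite[\S\S13.8--13.9]{carter} contain a unipotent character whose degree is a fixed polynomial in $q^m$ with positive leading coefficient at most $1/2$.

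If $L$ is of type $A$, embed it in a connected reductive group $L'$ over $\bF_q$ with connected center $Z'$ and the same derived group. Then $L'$ is easy. For sufficiently divisible $m$, Proposition \ref{p:criterion} shows that $\Theta$ is trivial on $\cC_m(L')$ but not on $\cC_m(L)$. Since $\Theta$ commutes with restriction, some $\psi\in\Irr(L^{F^m})$ does not extend to $L'^{F^m}$. Choose $\psi'\in\Irr(L'^{F^m}\mid\psi)$. The ratio $\psi'(1)/\psi(1)$ is an integer greater than $1$. It is at most
\[
[L'^{F^m}:L^{F^m}Z'^{F^m}]\leq|Z/Z^\circ|.
\]
Now apply Lemma \ref{l:typeA} and \eqref{e:estimate} to $\psi'$.
\end{proof}

\section{The proofs of the main results}\label{s:proofs}

\subsection{Proof of Theorems \ref{t:structure} and \ref{t:main}(a)}\label{ss:proof-a}

Let $G$ be easy and let $\chi\in\Irr(G^F)$. By Proposition \ref{p:reduction}, there is a Heisenberg triple $(G',H,\nu)$ derived from $(G,1,1)$ such that $\chi$ is induced from some $\chi'\in\Irr(G'^F\mid\nu_F)$. Fix any such triple, and define $U$, $V$, $K$, $L$ for it as in \S\ref{ss:setup}.

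The triple is easy by Lemma \ref{l:refine}(b). By Theorem \ref{t:heis}, $G'$ is connected, $K=1$, and $L$ is easy. By Proposition \ref{p:classification}, $L$ is of type $A$ with connected center. By (A5), $\dim V=2v$ is even. So the unique $\eta\in\Irr(U^F\mid\nu_F)$ has degree $q^v$. It has an extension $\et$ to $G'^F$ by Proposition \ref{p:extension}, and Gallagher's theorem gives $\chi'=\et\psi$ with $\psi\in\Irr(L^F)$. This proves Theorem \ref{t:structure}.

Write $\psi(1)=f_\psi(q)$ as in Lemma \ref{l:typeA}. Then $\chi(1)=f(q)$, where
\[
f=(P_G/P_{G'})\cdot X^v\cdot f_\psi.
\]
Since $P_{G'}=X^{\dim U}P_L$ and $v\leq\dim U$, the polynomial $f$ is a monic divisor of $P_G$. This proves Theorem \ref{t:main}(a). For later use we record that
\begin{equation}\label{e:d}
\deg f\leq d:=\dim G-\dim G'+v+N(L).
\end{equation}

\subsection{Proof of Theorem \ref{t:main}(b)}

Let $G$ be connected and not easy. By Proposition \ref{p:criterion}(c), after replacing $F$ with a power we can find $\chi\in\Irr(G^F)$ with $\Theta\chi\neq\chi$. Let $(G',H,\nu)$ be a Heisenberg triple attached to $\chi$ by Proposition \ref{p:reduction}. It is not easy, by Proposition \ref{p:criterion}(b) and Lemma \ref{l:formal}(a). Put $\Pi=G'/G'^\circ$. By Theorem \ref{t:heis}, either $L$ is not easy, or $K\neq1$, or $\Pi\neq1$.

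Let $m$ be sufficiently divisible, and write $\sigma=F^m$. In particular, we assume that $\sigma$ acts trivially on $\Pi$ and $K$, that $L$ splits over $\bF_{q^m}$, and that $q^m>3$. Choose $\eta\in\Irr(U^\sigma\mid\nu_\sigma)$, an extension $\et$ of $\eta$ to $(G'^\circ)^\sigma$, a character $\psi\in\Irr(L^\sigma)$, and a character $\chi'\in\Irr(G'^\sigma\mid\et\psi)$. Then $\chi'(1)=e\,\eta(1)\psi(1)$ with $1\leq e\leq|\Pi|$. By Lemma \ref{l:refine}(a), $\chi'$ induces to an irreducible character $\chi_m$ of $G^\sigma$. By \eqref{e:estimate} and \eqref{e:heis-degree},
\[
\chi_m(1)=(1+o(1))\,\frac{e}{|\Pi|}\,|K|^{-1/2}\,\psi(1)\,q^{m(\dim G-\dim G'+\frac12\dim V)}
\]
as $m\to\infty$. We now specify the choices.
\begin{itemize}
\item If $L$ is not easy, take $\psi$ as in Lemma \ref{l:noneasy}.
\item If $L$ is easy and $K\neq1$, take $\psi=1$.
\item If $L$ is easy and $K=1$, then $\Pi\neq1$. Take $\psi=1$. By \eqref{e:commutator}, the linear characters of $L^\sigma$ have order prime to $p$. As $\eta(1)$ is a power of $p$, exactly one extension $\et$ has determinant of $p$-power order; choose that one. Since $\eta$ is unique, this $\et$ is $G'^\sigma$-invariant. Hence $e^2\leq|\Pi|$, and $e/|\Pi|\leq2^{-1/2}$.
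\end{itemize}
In each case, for large $m$ we have $\chi_m(1)=tq^{ma/2}$ with $a\in\bZ$ and $\varepsilon\leq t\leq3/4$, where $\varepsilon>0$ does not depend on $m$. The ratio of such a number to any integral power of $q^m$ is either at most $3/4$ or at least $\varepsilon q^{m/2}$. For large $m$, \eqref{e:estimate} shows that it is not the value at $q^m$ of a monic divisor of the order polynomial. \qed

\subsection{Proof of Theorem \ref{t:units}}\label{ss:proof-units}

The ring $\fo$ is an algebra over the ring of Witt vectors $W(\bF_q)$, and hence so is $A$. Put $A_k=A\otimes_{W(\bF_q)}W(k)$. Following Greenberg \cite{greenberg}, write $A$ as a sum of cyclic $W(\bF_q)$-modules and use Witt coordinates. This makes $A_k$ an affine space over $\bF_q$ whose ring operations are morphisms. Its unit group $G$ is an open subvariety and a linear algebraic group, with
\[
G^{F^m}=\bigl(A\otimes_{W(\bF_q)}W(\bF_{q^m})\bigr)^\times.
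\]
Counting points for $m$ prime to all the $d_i$ gives $P_G=X^j\prod_iP_{GL_{n_i}}(X^{d_i})$.

The centralizer in $A_k$ of an element $g\in G$ is a finitely generated $W(k)$-submodule. It is therefore the image of a product of truncated Witt groups under a morphism, and so it is irreducible. Its open subset $Z_G(g)$ is irreducible too. Thus $G$ is easy, and Theorem \ref{t:main}(a) applies. \qed

\subsection{Proof of Theorem \ref{t:onn}}

Only the bound on $\deg f$ remains to be proved. For $r=1$ it is contained in Lemma \ref{l:typeA}, so assume that $r\geq2$. The next lemma is proved by the usual Clifford theory for $GL_n(\fo_r)$. The use of an Iwahori order when $r$ is odd is borrowed from the construction of regular representations in \cite{ss}.

\begin{lem}\label{l:bound}
Let $\xi_0$ be a nontrivial additive character of $\bF_q$, and let $\bar b\in M_n(\bF_q)$ have all its eigenvalues in $\bF_q$. If $\chi\in\Irr(GL_n(\fo_r))$ lies over the character $1+\varpi^{r-1}x\mapsto\xi_0(\tr\bar b\bar x)$, then
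\[
\chi(1)\leq(1-q^{-1})^{-n}\,q^{r\binom n2}.
\]
\end{lem}

\begin{proof}
We may assume that $\bar b$ is upper triangular. Choose an additive character $\xi$ of $\fo_r$ with $\xi(\varpi^{r-1}x)=\xi_0(\bar x)$, and put $s=\lfloor r/2\rfloor$. The group $J_1=1+\varpi^{r-s}M_n(\fo_r)$ is commutative. So $\chi$ contains a character $1+x\mapsto\xi(\tr bx)$ of $J_1$, where $b\in M_n(\fo)$ lifts $\bar b$.

If $r$ is even, put $\fa=M_n(\fo)$. If $r$ is odd, let $\fa$ be the ring of matrices in $M_n(\fo)$ that are upper triangular modulo $\varpi$. Let $J\supset J_1$ be the image of $1+\varpi^s\fa$ in $GL_n(\fo_r)$, and define
\[
\theta_b(1+\varpi^sx)=\xi(\varpi^s\tr bx)\prod_{i=1}^nc_i(\bar x_{ii})\qquad(x\in\fa).
\]
Here $c_i=1$ if $r$ is even. If $r$ is odd, $c_i:\bF_q\to\bC^\times$ is a function satisfying
\[
c_i(y+z)=c_i(y)c_i(z)\,\xi_0(\bar b_{ii}yz)^{-1}.
\]
Such a function exists because a symmetric $2$-cocycle of an abelian group with values in $\bC^\times$ is a coboundary. In the odd case, $\xi(\varpi^{2s}\tr bxy)=\prod_i\xi_0(\bar b_{ii}\bar x_{ii}\bar y_{ii})$ for $x,y\in\fa$. So in both cases $\theta_b$ is a linear character of $J$ that extends the given character of $J_1$.

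Changing $b$ by elements of $\varpi^sM_n(\fo)$ multiplies $\theta_b$ by all the characters of $J/J_1$. We may therefore assume that $\chi$ contains $\theta_b$. Changing $b$ modulo $\varpi^r$, we may also assume that its characteristic polynomial has nonzero discriminant.

Then $R=\fa\cap\fo[\varpi^{-1},b]$ is a commutative $\fo$-algebra, free of rank $n$. Let $\Delta$ be the image of $R^\times$ in $GL_n(\fo_r)$. It normalizes $J$. It also fixes $\theta_b$, because it commutes with $b$ and conjugation by $\fa^\times$ preserves the $\bar x_{ii}$ when $r$ is odd. As $\Delta$ is commutative, so is $\Delta J/\Ker\theta_b$. Hence $\chi$ contains a linear character of $\Delta J$, and $\chi(1)\leq[GL_n(\fo_r):\Delta J]$.

Since $R\cap\varpi^s\fa=\varpi^sR$, we have
\[
[\Delta J:J]=|(R/\varpi^sR)^\times|\geq q^{ns}(1-q^{-1})^n.
\]
On the other hand, $[GL_n(\fo_r):J]\leq q^{n^2s+(r-2s)\binom n2}$. Dividing gives the lemma.
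\end{proof}

Let $G$ be the group attached to $A=M_n(\fo_r)$ in \S\ref{ss:proof-units}. Then $G^{F^m}=GL_n(\fo^{(m)}_r)$, where $\fo^{(m)}$ is the unramified extension of $\fo$ of degree $m$. The subgroup $H_1=1+\varpi^{r-1}A_k$ is connected, normal, commutative and unipotent. As a group with an action of $F$, it is $M_n(k)$.

Let $\chi\in\Irr(G^F)$. It lies over a character $x\mapsto\xi_0(\tr\bar bx)$ of $H_1^F=M_n(\bF_q)$. By (A2), this character is the trace function of an $F$-fixed element $\nu_1\in H_1^*$. Refine $(G,1,1)$ by means of $(H_1,\nu_1)$, and then apply Proposition \ref{p:reduction}. We obtain a Heisenberg triple $(G',H,\nu)$ as in \S\ref{ss:proof-a}, with $H\supset H_1$ and $\nu|_{H_1}=\nu_1$. Thus $\chi(1)=f(q)$, where $f$ is a monic divisor of $P_G=X^{(r-1)n^2}P_{GL_n}$ whose degree is at most the number $d$ of \eqref{e:d}.

Now use the same triple over $\bF_{q^m}$, and take for $\psi$ the Steinberg character of $L^{F^m}$, which has degree $q^{mN(L)}$. By Lemma \ref{l:refine}(a), inducing $\et\psi$ gives an irreducible character $\chi_m$ of $G^{F^m}$. It has degree $(1+o(1))q^{md}$ and lies over $(\nu_1)_{F^m}$.

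The connected cover of the commutative group $H_1$ is commutative, since its commutator map takes values in a finite group. It follows from the definition of the trace function that
\[
(\nu_1)_{F^m}(x)=(\nu_1)_F\bigl(x+F(x)+\dots+F^{m-1}(x)\bigr)=\xi_0\bigl(\tr_{\bF_{q^m}/\bF_q}\tr\bar bx\bigr).
\]
If $n!$ divides $m$, all eigenvalues of $\bar b$ lie in $\bF_{q^m}$. Lemma \ref{l:bound}, applied to $\fo^{(m)}$, then gives $\chi_m(1)\leq(1+o(1))q^{mr\binom n2}$. Letting $m\to\infty$, we conclude that $d\leq r\binom n2$. \qed

\section*{Appendix A: Results on Serre duality}

We state the results of \cite[Appendix A]{bo} that are used above, identifying $\mathbb Q_p/\bZ_p$ with $\mu$. They are formulated there for perfect group schemes. Perfectization changes neither $k$-points nor \'etale covers. Throughout, $H$ is a connected unipotent group.

\medbreak\noindent\textbf{(A1)} (\cite[\S A.12]{bo}.) The functor that assigns to a perfect $k$-scheme $S$ the group of central extensions of $H\times S$ by $\mu$ is represented by a perfect commutative unipotent group. Its group of $k$-points is $H^*$.

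We use two formal consequences. Let an arbitrary algebraic group $G$ act on $H$. First, the perfectization of $G$ acts regularly on $H^*$, so stabilizers are closed. Second, if $G$ fixes $\nu$, then the pullback of $\nu$ along the action $G\times H\to H$ is isomorphic to the constant family. The isomorphism is unique because $H$ is connected. It therefore defines an algebraic action of $G$ on $\Ht$ that is trivial on $C$.

\medbreak\noindent\textbf{(A2)} (\cite[\S\S A.5, A.8]{bo}; the duality is due to Serre and B\'egueri.) Suppose $H$ is commutative. Then $H^*$ is connected of dimension $\dim H$, and restriction $H^*\to W^*$ is surjective for every closed connected subgroup $W$. If $H$ is defined over $\bF_q$, then $\nu\mapsto\nu_F$ is an isomorphism $(H^*)^F\to\Hom(H^F,\mu)$.

\medbreak\noindent\textbf{(A3)} (\cite[\S A.13]{bo}.) Let $H\subset Z$ be closed connected normal subgroups of a connected unipotent group $U$, with $[U,Z]\subset H$. Let $\nu\in H^*$ be $U$-invariant. For $u\in U$, the pullback of $\nu$ along $z\mapsto[u,z]$ descends to an element $\vp(uH)\in(Z/H)^*$. This defines a homomorphism of perfect groups $\vp:U/H\to(Z/H)^*$.

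\medbreak\noindent\textbf{(A4)} (\cite[\S A.14]{bo}.) In the situation of (A3), suppose that all the data are defined over $\bF_q$ and that $\vp$ vanishes on $Z/H$. Equivalently, the commutator map $Z\times Z\to H$ lifts to $\Ht$. Then $\nu$ extends to an $F$-fixed element of $Z^*$.

\medbreak\noindent\textbf{(A5)} (\cite[\S\S A.9--A.11]{bo}.) In the situation of (A3), suppose that $Z=U$ and that $K=\Ker\vp$ is finite. For $g\in U$ with $gH\in K$, let $c_g:U\to\Ht$ be the unique lift of $u\mapsto[g,u]$ with $c_g(1)=1$. Then $gH\mapsto c_g(g)\in C$ is a nondegenerate quadratic form on $K$. In particular, it is identically $1$ only if $K=1$. If $K=1$, then $\dim U/H$ is even.

To match this with the language of \cite{bo}, note that $\vp$ defines a skewsymmetric bi-extension of $U/H$ \cite[\S A.13]{bo}. Its pullback to $U\times U$ is the pullback of $\nu$ by the commutator map. There the canonical trivialization over $K\times(U/H)$ becomes $(g,u)\mapsto c_g(u)$, and the trivialization along the diagonal becomes the constant $1$. The quadratic form of \cite[\S A.10]{bo} is the ratio of these two trivializations.

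\end{document}
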